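\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\Z}{{\rm Z}}
\newcommand{\GG}{{\rm G}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\HH}{\mathcal H}
\newcommand{\CAT}{{\sf CAT}}
\newcommand{\md}{{\sf md}}
\newcommand{\rad}{{\sf rad}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\Lip}{{\rm Lip}}
\renewcommand{\d}{{\rm d}}
\newcommand{\eps}{\varepsilon}
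\newcommand{\limi}{\varliminf}
\newcommand{\restr}[1]{\lower3pt\hbox{$|_{#1}$}}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}

\begin{document}

\title{Unit density and rectifiability in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that a metric space whose Hausdorff measure $\HH^\alpha$ is finite and has density one almost everywhere must be rectifiable. It fails for every integer $\alpha\geq2$, already for compact subsets of $\ell^1$. Density one does not even force the dimension to be an integer: every real $\alpha\geq 9$ occurs.

The examples come from metric groups in which every ball has exactly the Euclidean measure. Two facts make this possible:
\begin{itemize}
\item[-] the measure of a ball, like the Korevaar-Schoen energy density, is determined by a first-order description of the distance from the centre alone, and such a description can exist at every point of a purely unrectifiable space,
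\item[-] in the product of a normed space and a weighted Hamming cube, the sharp isodiametric inequality reduces by duality to a convexity estimate for real valued Lipschitz functions.
\end{itemize}
For subsets of $\CAT(0)$ spaces we prove that the conjecture is true, and that density one is equivalent to strong rectifiability.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

One of the founding results of geometric measure theory is Besicovitch's theorem \cite{Bes} that a planar set of finite length is rectifiable if and only if its density is one at almost every point. In dimension $\alpha>0$, for a set $E$ with $0<\HH^\alpha(E)<\infty$, the density condition reads
\begin{equation}
\label{eq:unit}
\lim_{r\downarrow0}\frac{\HH^\alpha(E\cap B_r(x))}{\omega_\alpha r^\alpha}=1\qquad\text{for $\HH^\alpha$-a.e.\ }x\in E.
\end{equation}
Marstrand \cite{Mar61} extended the theorem to two-dimensional subsets of $\R^3$, and Mattila \cite{Mat75} to all integer dimensions and codimensions. Marstrand \cite{Mar64} also proved that in Euclidean spaces \eqref{eq:unit} forces $\alpha$ to be an integer.

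Both rectifiability and \eqref{eq:unit} make sense in any metric space, and Kirchheim \cite{Kir94} deduced from his metric differentiability theorem that the first always implies the second. The converse is a long-standing conjecture, for which we refer to \cite{JM23} and to the survey \cite{Mat23}:
\begin{equation}
\label{eq:conj}
\text{in any metric space, \eqref{eq:unit} implies that $\alpha\in\N$ and that $E$ is $\alpha$-rectifiable.}
\end{equation}
For $\alpha=1$ it was proved by Preiss and Ti\v ser \cite{PT92}. For larger $\alpha$, the results we are aware of concern particular ambient spaces: Hilbert spaces (Chleb\'ik, see \cite{Mat23}), finite dimensional strictly convex normed spaces (Wilson \cite{Wil}) and homogeneous groups with a smooth-box norm (Julia and Merlo \cite{JM23}).

The precise value of the limit in \eqref{eq:unit} is essential here. In Euclidean spaces the mere existence of a positive and finite density gives rectifiability, by Preiss' theorem \cite{Pre87}. In metric spaces this fails for simple reasons: the line with the distance $|x-y|^{1/2}$ has $2$-density $\frac12$ everywhere. It fails even for $\alpha=1$, by an example of Bate \cite{Bate23}. The value one carries the additional information that small balls have almost maximal measure among all sets with the same diameter. Thus a counterexample to \eqref{eq:conj} has to satisfy, in the limit of small scales, the sharp isodiametric inequality.

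\bigskip

In this paper we show that \eqref{eq:conj} is false, and we identify a large class of ambient spaces in which it is true. More precisely:
\begin{itemize}
\item[i)] For every integer $n\geq2$ there is a proper and purely $n$-unrectifiable metric space $\X$ such that
\begin{equation}
\label{eq:exact}
\HH^n(B_r(p))=\omega_nr^n\qquad\forall p\in\X,\ r>0.
\end{equation}
It embeds isometrically in $\ell^1$, and all its compact subsets of positive measure satisfy \eqref{eq:unit} (Theorem \ref{thm:integer}). Hence $1$ is the only positive integer dimension in which \eqref{eq:conj} holds.
\item[ii)] For every real $\alpha\geq9$ there is a proper metric space satisfying \eqref{eq:exact} with $\alpha$ in place of $n$ (Theorem \ref{thm:real}). Hence the part of \eqref{eq:conj} about the dimension fails as well.
\item[iii)] The conjecture holds for subsets of $\CAT(0)$ spaces and of uniformly convex Banach spaces, with no assumption on the dimension of these. In the $\CAT(0)$ case \eqref{eq:unit} is equivalent to strong rectifiability (Theorem \ref{thm:cat}). Uniform convexity cannot be weakened to strict convexity (Remark \ref{re:strict}).
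\end{itemize}

Our construction can be compared with the method by which Gigli and Tyulenev \cite{GT} construct the Korevaar-Schoen energy on strongly rectifiable spaces. Having no monotonicity formula, they compute averages over small balls from first-order data only, namely a chart $\varphi$ which almost preserves the measure and an expansion of the form
\begin{equation}
\label{eq:onepoint}
\sfd(u(q),u(p))\approx\md_p(u)\big(\varphi(q)-\varphi(p)\big).
\end{equation}
They then control the seminorm $\md_p(u)$ by duality with real valued $1$-Lipschitz functions, whose differential is a closed operator.

In \eqref{eq:onepoint} only distances from the centre $p$ appear. So, as far as the measure of balls is concerned, the chart may change with $p$ and need not have a Lipschitz inverse. This leaves room for unrectifiable spaces, and duality together with the closure of the differential is what shows that our examples are indeed unrectifiable.

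Here is how this works for $n=2$. Let $\GG$ be the group of binary expansions $\sigma=(\sigma_i)$, added digit by digit modulo 2, with the norm $|\sigma|:=\sum_i2^{-i}\sigma_i$ and a Haar measure $\nu$. This is the space found by Bate in \cite{Bate23}. We take $\X:=\R\times\GG$ with the sum of the two distances. For $p=(x,\sigma)$ the map
\[
\varphi_p(y,\tau):=(y-x,|\tau+\sigma|)\in\R\times[0,\infty)
\]
sends $\mm:=\mathcal L^1\times\nu$ to a multiple of the Lebesgue measure, and $\sfd(q,p)=\|\varphi_p(q)\|_{\ell^1}$ for every $q$. In other words \eqref{eq:onepoint} holds for the identity map with no error, and therefore $\mm(B_r(p))=cr^2$.

The main new point is the isodiametric inequality. It is false in $\GG$, which has balls whose diameter equals their radius, but the factor $\R$ restores it. If $A\subset\X$ has diameter $2r$, the half-lengths of its sections are bounded by the positive part of a $1$-Lipschitz function $f$, defined on a compact subgroup of $\GG$, whose mean is at most that of $r-|\sigma|$. Thus $\mm(A)\leq2\int f^+\,\d\nu$. The function $t\mapsto t^+$ is \emph{convex}, and among $1$-Lipschitz functions with given mean, integrals of convex functions are maximized by $a-|\sigma|$, with $a$ constant. This gives $\mm(A)\leq\mm(B_r(p))$.

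\bigskip

The last argument works for the weights $\lambda^i$ in place of $2^{-i}$, for any $\lambda\in(0,1)$, and this produces isodiametric spaces of non-integer dimension. In these spaces the measure of $B_r(p)$ is a power of $r$ multiplied by a periodic function of $\log r$. To obtain $(ii)$ we take a further product with $\R^3$, combining the distances by a norm chosen to average the periodic factor over exactly one period.

For $(iii)$ we blow up the set. The isodiametric inequality gives the reflection property used by Marstrand and Mattila, and we combine it with a comparison of measures under the midpoint map to see that the blow-up is a normed space. Bate's tangent criterion \cite{Bate22} then gives rectifiability, and metric differentiability gives the almost isometric charts.

\bigskip

The threshold $9$ comes from a concavity requirement in the averaging step, and we do not claim that it is optimal. We leave open whether \eqref{eq:unit} can hold for non-integer $\alpha\in(1,9)$.

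\section{Preliminaries}
\subsection{Hausdorff measures, densities and model spaces}
All balls $B_r(x)$ are closed, and $t^+:=\max\{t,0\}$. For $\alpha>0$ we put $\omega_\alpha:=\pi^{\alpha/2}/\Gamma(1+\frac\alpha2)$ and $\HH^\alpha:=\sup_{\delta>0}\HH^\alpha_\delta$, where
\[
\HH^\alpha_\delta(E):=\inf\Big\{\sum_i\omega_\alpha\Big(\frac{\diam A_i}2\Big)^\alpha\ :\ E\subset\bigcup_iA_i,\ \diam A_i\leq\delta\Big\}.
\]
A Borel subset $E$ of a complete metric space has \emph{unit $\alpha$-density} if $0<\HH^\alpha(E)<\infty$ and \eqref{eq:unit} holds.

We need two classical density theorems which are valid in every metric space, see \cite[2.10.18, 2.10.19]{Fed69}.
\begin{theorem}\label{thm:fed}
Let $E$ be a Borel set with $\HH^\alpha(E)<\infty$ and put $\mm:=\HH^\alpha\restr E$. Then:
\begin{itemize}
\item[i)] for $\mm$-a.e.\ $x$ we have
\[
\lim_{\delta\downarrow0}\ \sup\Big\{\frac{\mm(A)}{\omega_\alpha(\diam A/2)^\alpha}\ :\ A\text{ closed},\ x\in A,\ 0<\diam A<\delta\Big\}\leq1,
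\]
\item[ii)] if $C\subset E$ is Borel, then $\mm(B_r(x)\setminus C)=o(r^\alpha)$ as $r\downarrow0$ for $\mm$-a.e.\ $x\in C$.
\end{itemize}
\end{theorem}

Both our examples and the blow-ups of sets with unit density belong to the following class.
\begin{definition}[Model spaces]\label{def:model}
A proper metric space $(\X,\sfd)$ with a Radon measure $\mm$ is an $\alpha$-model if there is $c>0$ such that
\begin{align}
\label{eq:unif}
\mm(B_r(x))&=c\,r^\alpha&&\forall x\in\X,\ r>0,\\
\label{eq:isod}
\mm(A)&\leq c\Big(\frac{\diam A}2\Big)^\alpha&&\forall A\subset\X\text{ compact and non-empty}.
\end{align}
\end{definition}

\begin{proposition}\label{prop:model}
In an $\alpha$-model we have $\HH^\alpha=\frac{\omega_\alpha}c\mm$. In particular $\HH^\alpha(B_r(x))=\omega_\alpha r^\alpha$ for all $x$ and $r$, and every compact set of positive measure has unit $\alpha$-density.
\end{proposition}
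\begin{proof}
Multiplying $\mm$ by a constant we can assume $c=\omega_\alpha$. Applying \eqref{eq:isod} to the closures of the sets in a cover we get $\mm\leq\HH^\alpha$.

Let $U$ be open and $\delta>0$. By the $5r$-covering lemma there are disjoint balls $B_{r_i}(x_i)\subset U$ with $r_i\leq\delta$ such that the balls $B_{5r_i}(x_i)$ cover $U$. Hence $\HH^\alpha_{10\delta}(U)\leq5^\alpha\mm(U)$, and by outer regularity $\mm$-negligible sets are $\HH^\alpha$-negligible. Since $\mm$ is doubling, Vitali's theorem gives disjoint balls $B_{\rho_i}(y_i)\subset U$ with $\rho_i\leq\delta$ covering $\mm$-almost all of $U$. Therefore
\[
\HH^\alpha_{2\delta}(U)\leq\sum_i\omega_\alpha\rho_i^\alpha\stackrel{\eqref{eq:unif}}=\mm(U).
\]
Letting $\delta\downarrow0$ and using outer regularity again we obtain $\HH^\alpha\leq\mm$ on Borel sets. The last claim is the Lebesgue density theorem for $\mm$.
\end{proof}

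\subsection{Metric differentials and rectifiable sets}
A subset $E$ of a metric space is \emph{$n$-rectifiable} if $\HH^n$-almost all of it is covered by countably many Lipschitz images of Borel subsets of $\R^n$. It is \emph{purely $n$-unrectifiable} if it meets each such image in a $\HH^n$-negligible set.

We say that $E$ is \emph{strongly $n$-rectifiable} if, for every $\eps>0$, $\HH^n$-almost all of $E$ is a countable disjoint union of Borel sets, each $(1+\eps)$-biLipschitz to a subset of the Euclidean space $\R^n$. For the measure $\HH^n\restr E$ this is the notion used in \cite{GP}, \cite{GT}, because the condition imposed there on the image measures is then automatic.

If $U\subset\R^n$ is Borel and $f:U\to\R$ is Lipschitz, we write $\d f$ for the differential of a Lipschitz extension of $f$. Almost everywhere on $U$ it does not depend on the extension, and it vanishes a.e.\ on each level set of $f$.

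The next statement collects results of Kirchheim \cite{Kir94}. For point $(ii)$ see \cite[Section 3]{AK00}. They are usually formulated for maps defined on all of $\R^n$, a case to which one reduces by embedding the image in $\ell^\infty$ through the distances from the points $y_j$ and extending each coordinate.
\begin{theorem}[Metric differential]\label{thm:kir}
Let $U\subset\R^n$ be Borel, $(\Y,\sfd_\Y)$ a metric space, $u:U\to\Y$ Lipschitz and $(y_j)\subset\Y$ a sequence whose closure contains $u(U)$. Then:
\begin{itemize}
\item[i)] for a.e.\ $x\in U$ there is a unique seminorm $\md_x(u)$ on $\R^n$ such that
\[
\sfd_\Y(u(y),u(z))=\md_x(u)(y-z)+o(|y-x|+|z-x|)\qquad\text{as $y,z\to x$ in $U$},
\]
\item[ii)] putting $f_j:=\sfd_\Y(u(\cdot),y_j)$, for a.e.\ $x\in U$ we have
\begin{equation}
\label{eq:dual}
\md_x(u)(\xi)=\sup_j|\d_xf_j(\xi)|\qquad\forall\xi\in\R^n,
\end{equation}
\item[iii)] the set $U_0$ of points where $\md_x(u)$ is undefined or is not a norm satisfies $\HH^n(u(U_0))=0$,
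\item[iv)] for every $\eps>0$ there are Borel sets $U_i\subset U\setminus U_0$, $i\geq1$, covering almost all of $U\setminus U_0$, and norms $\nn_i$ such that $u:(U_i,\nn_i)\to\Y$ is a $(1+\eps)$-biLipschitz embedding.
\end{itemize}
\end{theorem}
We shall use the closure of the differential in the following form.
\begin{lemma}\label{le:closure}
Let $U\subset\R^n$ be Borel and let $f_m:U\to\R$ be $L$-Lipschitz functions, each taking finitely many values, which converge uniformly to $f$. Then $\d f=0$ a.e.\ on $U$.
\end{lemma}
\begin{proof}
The extensions $F_m(x):=\inf_{y\in U}(f_m(y)+L|x-y|)$ are $L$-Lipschitz and converge uniformly on $\R^n$ to the analogous extension $F$ of $f$. Thus $\d F_m\to\d F$ weakly$^*$ in $L^\infty$. Since $\d F_m=0$ a.e.\ on $U$, the same is true for $\d F$.
\end{proof}

Finally, let $\mm$ be a finite Borel measure on a complete and separable space $(\Z,\sfd)$, and let $x$ be in its support. A \emph{tangent} at $x$ is a limit of the pointed spaces $(\Z,\sfd/r_i,\mm/\mm(B_{r_i}(x)),x)$ along some $r_i\downarrow0$. Convergence means that, after isometric embeddings in a common complete and separable space, the base points converge and the measures converge in duality with bounded continuous functions with bounded support. The limit is unique up to measure preserving isometries of the supports. We need one implication of the main theorem of \cite{Bate22}.
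\begin{theorem}[Bate]\label{thm:bate}
Let $n\in\N$ and let $E$ be a Borel subset of a complete and separable metric space with $\HH^n(E)<\infty$. Assume that for $\HH^n$-a.e.\ $x\in E$ the lower $n$-density of $E$ at $x$ is positive, and that there is $K_x\geq1$ such that every tangent of $\HH^n\restr E$ at $x$ has support $K_x$-biLipschitz to $\R^n$. Then $E$ is $n$-rectifiable.
\end{theorem}
This result is used only in Section \ref{se:cat}.

\section{Unrectifiable spaces with unit density}
\subsection{The groups $\GG_\lambda$ and their Lipschitz functions}
Fix $\lambda\in(0,1)$ and define $s>0$ by $\lambda^s=\frac12$. Let $\GG_\lambda$ be the set of sequences $\sigma\in\{0,1\}^{\mathbb Z}$ which vanish for all sufficiently negative indices, with coordinatewise addition modulo 2. We put
\[
|\sigma|:=\sum_{i\in\mathbb Z}\lambda^i\sigma_i,\qquad\qquad\sfd_\GG(\sigma,\tau):=|\sigma+\tau|=\sum_{i\in\mathbb Z}\lambda^i|\sigma_i-\tau_i|.
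\]
The map $\sigma\mapsto(\lambda^i\sigma_i)_i$ is an isometric embedding in $\ell^1(\mathbb Z)$. For $j\in\mathbb Z$ the subgroup
\[
\GG^j:=\{\sigma\in\GG_\lambda\ :\ \sigma_i=0\text{ for every }i<j\}
\]
is compact and open, and has diameter $D_j:=\sum_{i\geq j}\lambda^i$. Every bounded set lies in some $\GG^j$, so $\GG_\lambda$ is proper.

Let $\nu$ be the Haar measure with $\nu(\GG^j)=2^{-j}$. Under its normalized restriction to $\GG^j$, the digits $\sigma_i$, $i\geq j$, are independent and uniformly distributed in $\{0,1\}$. In particular
\begin{equation}
\label{eq:mean}
\fint_{\GG^j}\sfd_\GG(\sigma,\tau)\,\d\nu(\sigma)=\frac{D_j}2\qquad\forall\tau\in\GG^j.
\end{equation}
Shifting the digits by one place is an automorphism of $\GG_\lambda$ which multiplies distances by $\lambda$ and measures by $\frac12=\lambda^s$.

The following is an instance of the classical comparison of martingales with bounded increments, which goes back to Hoeffding \cite{Hoe63}.
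\begin{lemma}[The distance function is extremal]\label{le:convex}
Let $f:\GG^j\to\R$ be $1$-Lipschitz and let $\Phi:\R\to\R$ be convex. Then
\begin{equation}
\label{eq:convex}
\int_{\GG^j}\Phi(f)\,\d\nu\leq\int_{\GG^j}\Phi(a-|\sigma|)\,\d\nu(\sigma),\qquad\text{where}\quad a:=\fint_{\GG^j}f\,\d\nu+\frac{D_j}2.
\end{equation}
\end{lemma}
\begin{proof}
Put $\epsilon_i:=1-2\sigma_i\in\{-1,1\}$. For $m\geq j$ let $f_m$ be the average of $f$ with respect to the digits $\sigma_i$ with $i\geq m$. Then $f_{m+1}=f_m+c_m\epsilon_m$, where $f_m$ and $c_m$ depend only on $\sigma_j,\ldots,\sigma_{m-1}$. Changing the $m$-th digit changes $f$ by at most $\lambda^m$, hence $|c_m|\leq\lambda^m/2$. Define
\[
g_m:=f_m+\frac12\sum_{i\geq m}\lambda^i\epsilon_i,\qquad\qquad b_m:=f_m+\frac12\sum_{i>m}\lambda^i\epsilon_i.
\]
The function $b_m$ does not depend on $\sigma_m$, and
\[
g_m=b_m+\tfrac12\lambda^m\epsilon_m,\qquad\qquad g_{m+1}=b_m+c_m\epsilon_m.
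\]
For every $b\in\R$ the function $c\mapsto\Phi(b+c)+\Phi(b-c)$ is even and convex, hence non-decreasing in $|c|$. Integrating first in $\sigma_m$ and then in the other digits we deduce
\[
\int_{\GG^j}\Phi(g_{m+1})\,\d\nu\leq\int_{\GG^j}\Phi(g_m)\,\d\nu.
\]
Since $g_j=a-|\sigma|$ and $g_m\to f$ uniformly as $m\to\infty$, we get \eqref{eq:convex}.
\end{proof}

On the other hand, Lipschitz maps with values in $\GG_\lambda$ are trivial to first order.
\begin{lemma}\label{le:mdzero}
Let $U\subset\R^n$ be Borel and $w:U\to\GG_\lambda$ Lipschitz. Then $\md_x(w)=0$ for a.e.\ $x\in U$.
\end{lemma}
\begin{proof}
We can assume that $U$ is bounded, so that $w(U)\subset\GG^j$ for some $j$. For $\tau\in\GG^j$, the function $f:=\sfd_\GG(w(\cdot),\tau)$ is the uniform limit as $m\to\infty$ of
\[
x\mapsto\sum_{i=j}^m\lambda^i|w(x)_i-\tau_i|.
\]
Each of these functions is $\Lip(w)$-Lipschitz and takes finitely many values. By Lemma \ref{le:closure} we have $\d f=0$ a.e.\ on $U$. Letting $\tau$ vary in a countable dense subset of $\GG^j$, we conclude by \eqref{eq:dual}.
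\end{proof}

\subsection{An isodiametric inequality for couples of sets}\label{se:couples}
Let $k\geq1$ and let $\|\cdot\|$ be a norm on $\R^k$. We denote by $\vol$ the multiple of the Lebesgue measure which gives mass one to the unit ball of this norm, and consider
\begin{equation}
\label{eq:defY}
\Y:=\R^k\times\GG_\lambda,\qquad\sfd_\Y\big((x,\sigma),(y,\tau)\big):=\|x-y\|+\sfd_\GG(\sigma,\tau),\qquad\mm_\Y:=\vol\times\nu.
\end{equation}
By translation invariance and Fubini's theorem, every ball of radius $r$ in $\Y$ has measure
\begin{equation}
\label{eq:defV}
V(r):=\int_{\GG_\lambda}\big((r-|\sigma|)^+\big)^k\,\d\nu(\sigma).
\end{equation}
The function $V$ is an increasing homeomorphism of $[0,\infty)$, and shifting the digits we see that
\begin{equation}
\label{eq:scal}
V(\lambda r)=\lambda^{k+s}V(r)\qquad\forall r\geq0.
\end{equation}
For $A\subset\Y$ compact we put $\rad(A):=V^{-1}(\mm_\Y(A))$, the radius of the balls having the same measure as $A$.

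The next inequality is the core of the construction. It may be compared with Kleitman's diameter theorem \cite{Kle66} for the cube with equal weights. For general weights that theorem has no analogue without the factor $\R^k$.
\begin{theorem}\label{thm:couples}
Let $A,A'\subset\Y$ be compact and non-empty. Then
\begin{equation}
\label{eq:couples}
\max_{p\in A,\ p'\in A'}\sfd_\Y(p,p')\geq\rad(A)+\rad(A').
\end{equation}
In particular $\mm_\Y(A)\leq V(\frac12\diam A)$.
\end{theorem}
\begin{proof}
Let $D$ be the left hand side of \eqref{eq:couples} and choose $j$ such that $A,A'\subset\R^k\times\GG^j$.

\noindent\emph{Step 1: the sections.} Let $P,P'\subset\GG^j$ be the projections of $A,A'$. For $\sigma\in P$ and $\tau\in P'$ let $A_\sigma,A'_\tau\subset\R^k$ be the corresponding sections, which are compact and non-empty, and put
\[
\rho(\sigma):=\vol(A_\sigma)^{1/k},\qquad\qquad\rho'(\tau):=\vol(A'_\tau)^{1/k}.
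\]
The set $A_\sigma-A'_\tau$ is contained in the ball of $(\R^k,\|\cdot\|)$ with centre $0$ and radius $D-\sfd_\GG(\sigma,\tau)$. The Brunn-Minkowski inequality therefore gives
\begin{equation}
\label{eq:bm}
\rho(\sigma)+\rho'(\tau)\leq D-\sfd_\GG(\sigma,\tau)\qquad\forall\sigma\in P,\ \tau\in P'.
\end{equation}

\noindent\emph{Step 2: passage to Lipschitz functions.} As in Kantorovich duality, we take conjugates twice. Define $f,f':\GG^j\to\R$ by
\[
f(\sigma):=\inf_{\tau\in P'}\big(D-\sfd_\GG(\sigma,\tau)-\rho'(\tau)\big),\qquad\quad f'(\tau):=\inf_{\sigma\in\GG^j}\big(D-\sfd_\GG(\sigma,\tau)-f(\sigma)\big).
\]
Both functions are finite and $1$-Lipschitz. By \eqref{eq:bm} we have $f\geq\rho$ on $P$, and by the definition of $f$ we have $f'\geq\rho'$ on $P'$. Moreover
\begin{equation}
\label{eq:conjug}
f(\sigma)+f'(\tau)+\sfd_\GG(\sigma,\tau)\leq D\qquad\forall\sigma,\tau\in\GG^j.
\end{equation}
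Let $a,a'$ be the numbers associated with $f,f'$ in \eqref{eq:convex}. Each of $f,f'$ is non-negative at some point, so the Lipschitz bound and \eqref{eq:mean} show that $a,a'\geq0$.

For $\sigma\in\GG^j$ let $\bar\sigma\in\GG^j$ be obtained by changing all the digits of index at least $j$. The map $\sigma\mapsto\bar\sigma$ preserves $\nu$, and $\sfd_\GG(\sigma,\bar\sigma)=D_j$. Choosing $\tau=\bar\sigma$ in \eqref{eq:conjug} and averaging over $\GG^j$ we get
\begin{equation}
\label{eq:aa}
a+a'\leq D.
\end{equation}

\noindent\emph{Step 3: conclusion.} Since $k\geq1$, the function $\Phi(t):=(t^+)^k$ is convex. Hence
\[
\mm_\Y(A)=\int_P\rho^k\,\d\nu\leq\int_{\GG^j}\Phi(f)\,\d\nu\stackrel{\eqref{eq:convex}}\leq\int_{\GG^j}\Phi(a-|\sigma|)\,\d\nu(\sigma)\leq V(a),
\]
that is $\rad(A)\leq a$. In the same way $\rad(A')\leq a'$, and \eqref{eq:couples} follows from \eqref{eq:aa}. For the last claim take $A'=A$.
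\end{proof}

\subsection{The counterexample in integer dimension}
\begin{theorem}\label{thm:integer}
Let $n\geq2$ be an integer, let $\|\cdot\|$ be a norm on $\R^{n-1}$ and equip $\X:=\R^{n-1}\times\GG_{1/2}$ with the distance in \eqref{eq:defY}. Then:
\begin{itemize}
\item[i)] $\X$ is an $n$-model, so that $\HH^n(B_r(p))=\omega_nr^n$ for every $p\in\X$ and $r>0$,
\item[ii)] $\X$ is purely $n$-unrectifiable.
\end{itemize}
In particular, $\ell^1$ contains a compact and purely $n$-unrectifiable set with unit $n$-density.
\end{theorem}
\begin{proof}\ \\
\noindent{\bf (i)} For $\lambda=\frac12$ the number $|\sigma|$ has binary digits $\sigma_i$. Thus on $\GG^j$, which has measure $2^{-j}$, it is uniformly distributed in $[0,2^{1-j}]$. It follows that $\sigma\mapsto|\sigma|$ sends $\nu$ to $\frac12\mathcal L^1\restr{[0,\infty)}$, and \eqref{eq:defV} becomes
\[
V(r)=\frac12\int_0^r(r-t)^{n-1}\,\d t=\frac{r^n}{2n}.
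\]
This is \eqref{eq:unif} with $c=\frac1{2n}$, and Theorem \ref{thm:couples} gives \eqref{eq:isod} with the same constant. Now apply Proposition \ref{prop:model}.

\noindent{\bf (ii)} Let $U\subset\R^n$ be Borel and $u=(v,w):U\to\R^{n-1}\times\GG_{1/2}$ Lipschitz. By Rademacher's theorem and Lemma \ref{le:mdzero}, for a.e.\ $x\in U$ we have
\[
\md_x(u)(\xi)=\|\d_xv(\xi)\|+\md_x(w)(\xi)=\|\d_xv(\xi)\|\qquad\forall\xi\in\R^n.
\]
The linear map $\d_xv:\R^n\to\R^{n-1}$ has non-trivial kernel, so $\md_x(u)$ is not a norm. By point $(iii)$ of Theorem \ref{thm:kir} we conclude that $\HH^n(u(U))=0$.

For the last statement take the $\ell^1$ norm on $\R^{n-1}$. Then $\X$ embeds isometrically in $\ell^1$, and by Proposition \ref{prop:model} the set $[0,1]^{n-1}\times\GG^0$ has unit $n$-density.
\end{proof}

\begin{remark}[Strictly convex ambient spaces]\label{re:strict}{\rm
Let $|\cdot|$ be the Euclidean norm on $\R^{n-1}$. On $\R^{n-1}\times\ell^1$ consider the norm
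\[
(x,y)\mapsto|x|+\sum_{i\geq0}|y_i|+\Big(|x|^2+\sum_{i\geq0}4^{-i}y_i^2\Big)^{1/2}.
\]
It is equivalent to the $\ell^1$ norm, and it is strictly convex because so is the last summand. Embed $E:=[0,1]^{n-1}\times\GG^0$ by $y_i:=2^{-i}\sigma_i$ and call $\sfd'$ the induced distance. If $\sfd$ is the distance in Theorem \ref{thm:integer} for the norm $2|\cdot|$, then $\sfd\leq\sfd'\leq\sfd+\sfd^2$. Hence $\sfd$ and $\sfd'$ are biLipschitz equivalent on $E$ and give the same Hausdorff measures and densities. Thus \eqref{eq:conj} also fails in a strictly convex Banach space.
}\fr\end{remark}

\begin{remark}[The Korevaar-Schoen energy on $\X$]{\rm
The energy studied in \cite{GT} does distinguish $\X$ from a Euclidean space. Let $n=2$, so that balls have $\mm_\Y$-measure $r^2/4$, and let $f(x,\sigma):=|\sigma|$. The part of $B_r(p)$ where $|f-f(p)|\leq r/8$ has measure at most $r^2/8$, hence
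\[
\fint_{B_r(p)}\frac{|f-f(p)|^2}{r^2}\,\d\mm_\Y\geq\frac1{128}\qquad\forall p\in\X,\ r>0.
\]
Yet $f$ is the uniform limit of the $1$-Lipschitz functions $\sum_{i\leq m}2^{-i}\sigma_i$, for which the same average vanishes when $r<2^{-m}$. So the limit energy is not lower semicontinuous.
}\fr\end{remark}

\section{Non-integer dimensions}
For general $\lambda$, the identity \eqref{eq:scal} only says that $V(r)/r^{k+s}$ is a periodic function of $\log r$. We now remove this oscillation while keeping the isodiametric inequality. It is here that we need Theorem \ref{thm:couples} for two different sets.

\begin{theorem}\label{thm:real}
For every real $\alpha\geq9$ there is an $\alpha$-model. In particular, there is a compact metric space with unit $\alpha$-density.
\end{theorem}
\begin{proof}
Put $s:=\alpha-4\geq5$, $\lambda:=2^{-1/s}$ and $\beta:=s+1=\alpha-3$. Let $\Y=\R\times\GG_\lambda$ and $V$ be as in Section \ref{se:couples}, with $k=1$.

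\noindent\emph{Step 1: the space.} Define $\psi:[0,1]\to[0,\infty)$ by
\begin{equation}
\label{eq:psi}
\psi(t)^3:=\max\{t,\lambda\}^{-\beta}-1=\int_{\max\{t,\lambda\}}^1\beta v^{-\beta-1}\,\d v.
\end{equation}
This function is non-increasing and positive on $[0,1)$, and it is concave by Lemma \ref{le:concave} below. Therefore
\[
\big\{(a,b)\in\R^2\ :\ |b|\leq1,\ |a|\leq\psi(|b|)\big\}
\]
is the unit ball of a norm $N$ on $\R^2$. This ball is symmetric about both axes, so $N$ is non-decreasing in each variable on $[0,\infty)^2$. For $a,b\geq0$ and $r>0$ we have
\begin{equation}
\label{eq:N}
N(a,b)\leq r\qquad\Leftrightarrow\qquad b\leq r\quad\text{and}\quad a\leq r\,\psi(b/r).
\end{equation}
Let $|\cdot|$ be the Euclidean norm on $\R^3$ and let $\vol$ be the multiple of $\mathcal L^3$ giving mass one to its unit ball. We set
\[
\X:=\R^3\times\Y,\qquad\sfd\big((z,y),(z',y')\big):=N\big(|z-z'|,\sfd_\Y(y,y')\big),\qquad\mm:=\vol\times\mm_\Y.
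\]
By the monotonicity of $N$, $\sfd$ is a distance, and $(\X,\sfd)$ is proper.

\noindent\emph{Step 2: the measure of balls.} The distance from any point of $\Y$ sends $\mm_\Y$ to the Stieltjes measure $\d V$. Thus by \eqref{eq:N} we have
\begin{equation}
\label{eq:ball}
\mm(B_r(p))=r^3\int_0^r\psi(t/r)^3\,\d V(t)\qquad\forall p\in\X,\ r>0.
\end{equation}
Inserting \eqref{eq:psi} and exchanging the order of integration we get
\[
\mm(B_r(p))=\beta r^3\int_\lambda^1V(rv)\,v^{-\beta-1}\,\d v=\beta r^{3+\beta}\int_{\lambda r}^r\frac{V(t)}{t^\beta}\,\frac{\d t}t.
\]
By \eqref{eq:scal} the positive function $V(t)/t^\beta$ is invariant under $t\mapsto\lambda t$. Hence the last integral does not depend on $r$. Since $3+\beta=\alpha$, this proves \eqref{eq:unif}.

\noindent\emph{Step 3: the isodiametric inequality.} Points are $\mm$-negligible, so let $A\subset\X$ be compact with $\diam A=2r>0$. Let $P\subset\R^3$ be its projection and $A_z\subset\Y$ its section over $z\in P$. For $t>0$ consider the Borel set
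\[
P_t:=\{z\in P\ :\ \rad(A_z)\geq t\}.
\]
Let $z,z'\in P_t$, possibly equal. By Theorem \ref{thm:couples} there are $y\in A_z$ and $y'\in A_{z'}$ with $\sfd_\Y(y,y')\geq2t$, and therefore
\[
N(|z-z'|,2t)\leq\sfd\big((z,y),(z',y')\big)\leq2r.
\]
By \eqref{eq:N}, $P_t$ is empty for $t>r$ and has diameter at most $2r\psi(t/r)$ for $t\leq r$. The isodiametric inequality in $\R^3$ then gives $\vol(P_t)\leq r^3\psi(t/r)^3$. Consequently
\[
\mm(A)=\int_PV(\rad(A_z))\,\d\vol(z)=\int_0^\infty\vol(P_t)\,\d V(t)\leq r^3\int_0^r\psi(t/r)^3\,\d V(t)\stackrel{\eqref{eq:ball}}=\mm(B_r(p)),
\]
which is \eqref{eq:isod}. The last claim follows from Proposition \ref{prop:model}.
\end{proof}

\begin{lemma}\label{le:concave}
Let $s\geq5$, $\lambda=2^{-1/s}$ and $\beta=s+1$. Then the function $\psi$ in \eqref{eq:psi} is concave.
\end{lemma}
\begin{proof}
Since $\psi$ is continuous, constant on $[0,\lambda]$ and decreasing on $[\lambda,1]$, it is enough to check that $\psi''\leq0$ on $(\lambda,1)$. There $\psi=h^{1/3}$ with $h(t)=t^{-\beta}-1$, so we need $hh''\leq\frac23(h')^2$.

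We have $\beta\geq6$ and $\lambda^\beta=\lambda/2$. Also $\lambda\geq2^{-1/5}>\frac67$, because $7^5>2\cdot6^5$. Hence for $t\in(\lambda,1)$
\[
\frac{h(t)h''(t)}{h'(t)^2}=\frac{\beta+1}\beta(1-t^\beta)\leq\frac76\Big(1-\frac\lambda2\Big)<\frac76\cdot\frac47=\frac23.\qedhere
\]
\end{proof}

\section{The case of a $\CAT(0)$ ambient space}\label{se:cat}
Here $\CAT(0)$ spaces are assumed complete, and we refer to \cite{BH99} for their basic theory. If $\Z$ is a $\CAT(0)$ space or a strictly convex Banach space, then any two points $y,z\in\Z$ have exactly one metric midpoint $h_y(z)$, and
\begin{equation}
\label{eq:bus}
\sfd(h_y(z),h_y(z'))\leq\tfrac12\sfd(z,z')\qquad\forall y,z,z'\in\Z.
\end{equation}
We first show that model spaces are closed under `reflections'. The argument is that of Marstrand and Mattila (\cite{Mar61}, \cite{Mat75}, see also \cite{JM23}) and requires no ambient space.
\begin{lemma}\label{le:refl}
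Let $\X$ be an $\alpha$-model, $x,y\in\X$ and $r:=\sfd(x,y)$. Then there is $z\in\X$ with $\sfd(x,z)=r$ and $\sfd(y,z)=2r$.
\end{lemma}
\begin{proof}
We can assume $r>0$. Write the maximum of $\sfd(y,\cdot)$ on the compact set $B_r(x)$ as $2r-2\delta$, with $\delta\in[0,\frac r2]$. By the triangle inequality it is enough to prove that $\delta=0$.

If $\delta>0$, put $t:=r-\frac\delta2$. The balls $B_t(x)$ and $B_{\delta/4}(y)$ are disjoint, and each has diameter at most $2t$. A point of the first and a point of the second are at distance at most $2r-2\delta+\frac\delta4\leq2t$. Thus their union has diameter at most $2t$ and measure greater than $ct^\alpha$, which contradicts \eqref{eq:isod}.
\end{proof}

\begin{proposition}[Rigidity of model spaces]\label{prop:rigid}
Let $\X$ be an $\alpha$-model isometrically contained in $\Z$, where $\Z$ is a $\CAT(0)$ space or a strictly convex Banach space. Then $\alpha\in\N$ and $\X$ is isometric to a normed space of dimension $\alpha$.
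\end{proposition}
\begin{proof}
Balls are taken in $\X$, which is closed in $\Z$. By Proposition \ref{prop:model} we can assume that $\mm=\HH^\alpha\restr\X$ and $c=\omega_\alpha$.

\noindent\emph{Step 1: $\X$ is convex.} Fix $y\in\X$ and consider the closed set $\X':=\{z\in\X:h_y(z)\in\X\}$. Lemma \ref{le:refl} and the uniqueness of midpoints give $h_y(\X'\cap B_{2r}(y))=B_r(y)$ for every $r>0$. Hence by \eqref{eq:bus}
\[
\omega_\alpha r^\alpha=\mm(B_r(y))\leq2^{-\alpha}\mm(\X'\cap B_{2r}(y))\leq2^{-\alpha}\mm(B_{2r}(y))=\omega_\alpha r^\alpha.
\]
So $\X\setminus\X'$ is relatively open and negligible, and therefore empty. Thus $\X$ contains the midpoint of any two of its points and, being closed, it is convex.

If $\Z$ is a strictly convex Banach space, Lemma \ref{le:refl} says that $2x-y\in\X$ for all $x,y\in\X$. A convex set with this property is an affine subspace. Its dimension is finite because $\X$ is proper, and it equals $\alpha$ because $\HH^\alpha$ is positive and finite on its balls. From now on we assume that $\Z$ is $\CAT(0)$.

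\noindent\emph{Step 2: $h_y$ is a similarity of $\X$.} Let $A\subset\X$ be compact and choose $r$ with $A\subset B:=B_{2r}(y)$. Since $h_y(B)=B_r(y)$, we have
\[
2^{-\alpha}\mm(B)\leq\mm(h_y(A))+\mm(h_y(B\setminus A))\leq\mm(h_y(A))+2^{-\alpha}\mm(B\setminus A),
\]
that is
\begin{equation}
\label{eq:noloss}
\mm(h_y(A))\geq2^{-\alpha}\mm(A).
\end{equation}
Suppose that \eqref{eq:bus} is strict for some $z,z'\in\X$. Then there are $t,\eps>0$ such that
\[
2\sfd(h_y(z),h_y(z'))+\eps\leq t<\sfd(z,z')-\eps.
\]
The balls $B_t(z)$ and $B_\eps(z')$ are disjoint, and $h_y$ maps both into $B_{t/2}(h_y(z))$. Applying \eqref{eq:noloss} to their union we get $t^\alpha\geq t^\alpha+\eps^\alpha$, which is absurd. So equality holds in \eqref{eq:bus} for all $y,z,z'\in\X$.

\noindent\emph{Step 3: $\X$ embeds in a Hilbert space.} Iterating $h_y$, we see from Step 2 that in every triangle of $\X$ the Alexandrov angles are equal to the comparison angles. By the flat triangle lemma \cite[II.2.9]{BH99}, the convex hull of such a triangle is isometric to a solid Euclidean triangle. In particular, for every constant speed geodesic $\gamma:[0,1]\to\X$ and $y\in\X$ we have
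\begin{equation}
\label{eq:flat}
\sfd^2(y,\gamma_t)=(1-t)\sfd^2(y,\gamma_0)+t\,\sfd^2(y,\gamma_1)-t(1-t)\sfd^2(\gamma_0,\gamma_1).
\end{equation}
For finitely supported signed measures on $\X$ put $Q(\eta,\eta'):=\iint\sfd^2\,\d\eta\,\d\eta'$. If $\eta'$ has total mass zero, then by \eqref{eq:flat} the function $z\mapsto Q(\delta_z,\eta')$ is affine along geodesics.

Let $\eta_1,\eta_2$ be finitely supported probability measures. Taking successive convex combinations along geodesics, we find $p_1,p_2\in\X$ such that $F(p_i)=\int F\,\d\eta_i$ for every $F$ which is affine along geodesics. Therefore
\[
Q(\eta_1-\eta_2,\eta_1-\eta_2)=Q(\delta_{p_1}-\delta_{p_2},\eta_1-\eta_2)=Q(\delta_{p_1}-\delta_{p_2},\delta_{p_1}-\delta_{p_2})=-2\sfd^2(p_1,p_2).
\]
Thus $Q(\eta,\eta)\leq0$ whenever $\eta$ has total mass zero. By Schoenberg's criterion \cite{Sch38}, this means that $\X$ embeds isometrically in a Hilbert space. We conclude by the Banach case treated in Step 1.
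\end{proof}

We can now prove \eqref{eq:conj} in these ambient spaces.
\begin{theorem}\label{thm:cat}
Let $\Z$ be a $\CAT(0)$ space or a uniformly convex Banach space, let $\alpha>0$ and let $E\subset\Z$ be Borel with $0<\HH^\alpha(E)<\infty$. Then the following are equivalent:
\begin{itemize}
\item[a)] $E$ has unit $\alpha$-density,
\item[b)] $\alpha\in\N$ and $E$ is $\alpha$-rectifiable.
\end{itemize}
If $\Z$ is $\CAT(0)$, they are also equivalent to:
\begin{itemize}
\item[c)] $\alpha\in\N$ and $E$ is strongly $\alpha$-rectifiable.
\end{itemize}
\end{theorem}
\begin{proof}
The implication $(c)\Rightarrow(b)$ is obvious and $(b)\Rightarrow(a)$ is Kirchheim's density theorem \cite{Kir94}.

\noindent{$(a)\Rightarrow(b)$} Put $\mm:=\HH^\alpha\restr E$, a finite measure on the complete and separable space $\bar E$. By Egorov's theorem, $\mm$-almost all of $E$ is covered by countably many compact sets $C\subset E$ on which both \eqref{eq:unit} and point $(i)$ of Theorem \ref{thm:fed} hold uniformly. This means that there is a function $\theta$, with $\theta(\delta)\to0$ as $\delta\downarrow0$, such that for all small $\delta>0$
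\begin{equation}
\label{eq:egorov}
\begin{aligned}
|\mm(B_r(y))-\omega_\alpha r^\alpha|&\leq\theta(\delta)\,r^\alpha&&\forall y\in C,\ r\in(0,\delta),\\
\mm(A)&\leq(\omega_\alpha+\theta(\delta))\Big(\frac{\diam A}2\Big)^\alpha&&\forall A\subset C\text{ closed},\ \diam A<\delta.
\end{aligned}
\end{equation}
Fix such a set $C$ and a point $x\in C$ with
\begin{equation}
\label{eq:denspoint}
\mm(B_r(x)\setminus C)=o(r^\alpha).
\end{equation}
By point $(ii)$ of Theorem \ref{thm:fed}, $\mm$-a.e.\ point of $C$ has this property. Let $r_i\downarrow0$, and put $C_i:=(C,\sfd/r_i)$ and $\mm_i:=r_i^{-\alpha}\mm\restr C$.

The first line of \eqref{eq:egorov} bounds, for large $i$, both the measure of the ball $B_R(x)\subset C_i$ and the cardinality of its $\eps$-separated subsets in terms of $R$, $\eps$ and $\alpha$ only. By Gromov's compactness theorem we can pass to a subsequence and embed the spaces $C_i$ in a common one, in such a way that the base points converge, the sets $C_i$ converge locally in the Hausdorff sense to a proper space $\X$, and the measures $\mm_i$ converge weakly to a measure $\mm_\infty$ on $\X$.

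We claim that $(\X,\mm_\infty)$ is an $\alpha$-model. If $y_i\in C_i$ converge to $y\in\X$, then \eqref{eq:egorov} and \eqref{eq:denspoint} give $\mm_i(B_t(y_i))\to\omega_\alpha t^\alpha$ for every $t>0$. The limit is continuous in $t$, so $\mm_\infty(B_t(y))=\omega_\alpha t^\alpha$. If $A\subset\X$ is compact and $A^\eps$ is its open $\eps$-neighbourhood in the common space, the second line of \eqref{eq:egorov} gives
\[
\mm_\infty(A)\leq\limi_{i\to\infty}\mm_i(A^\eps)\leq\omega_\alpha\Big(\frac{\diam A}2+\eps\Big)^\alpha.
\]
Letting $\eps\downarrow0$ the claim follows.

Choosing an approximating sequence for each point, we embed $\X$ isometrically in an ultralimit of the pointed spaces $(\Z,\sfd/r_i,x)$. If $\Z$ is $\CAT(0)$, so is this ultralimit (\cite[II.3.10]{BH99}). If $\Z$ is a uniformly convex Banach space, the ultralimit is an ultrapower of $\Z$ and is again uniformly convex. By Proposition \ref{prop:rigid}, $\alpha$ is an integer and $\X$ is a normed space of dimension $\alpha$. By John's theorem, $\X$ is $\sqrt\alpha$-biLipschitz to $\R^\alpha$.

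In view of \eqref{eq:unit} and \eqref{eq:denspoint}, every tangent of $\mm$ at $x$ is, up to a constant factor in the measure, one of the limits $(\X,\mm_\infty)$ just described. Hence Theorem \ref{thm:bate} applies and $E$ is $\alpha$-rectifiable.

\noindent{$(b)\Rightarrow(c)$} This implication is known, and we include the short proof. Put $n:=\alpha$ and let $u:U\to\Z$ be Lipschitz, with $U\subset\R^n$ Borel. Let $x$ be a density point of $U$ at which $\nn:=\md_x(u)$ exists.

For any four points of a $\CAT(0)$ space, the sum of the squares of the two diagonals is at most the sum of the squares of the four sides. Given $\xi,\zeta\in\R^n$, apply this to the images of points of $U$ at distance $o(t)$ from $x$, $x+t\xi$, $x+t(\xi+\zeta)$ and $x+t\zeta$. Dividing by $t^2$ and letting $t\downarrow0$, from point $(i)$ of Theorem \ref{thm:kir} we get
\[
\nn(\xi+\zeta)^2+\nn(\xi-\zeta)^2\leq2\nn(\xi)^2+2\nn(\zeta)^2.
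\]
Replacing $\xi,\zeta$ by $\xi+\zeta,\xi-\zeta$ gives the opposite inequality, so $\nn$ satisfies the parallelogram law.

Now fix $\eps>0$ and let $U_i,\nn_i$ be as in point $(iv)$ of Theorem \ref{thm:kir}, discarding the negligible $U_i$. Pick a density point $x_i\in U_i$ of $U_i$. The norms $\nn_i$ and $\md_{x_i}(u)$ are then within a factor $1+\eps$ of each other, and the latter is Euclidean. Hence $u(U_i)$ is $(1+\eps)^2$-biLipschitz to a subset of the Euclidean space $\R^n$.

By point $(iii)$ of the same theorem, the sets $u(U_i)$ cover $\HH^n$-almost all of $u(U)$. Exhausting each $U_i$ by compact sets, up to a negligible set, we can take these images Borel. To obtain $(c)$ we do this for countably many maps $u$ whose images cover almost all of $E$, intersect the resulting sets with $E$ and make them disjoint.
\end{proof}

\end{document}
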